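# Distributed Exact Shortest Paths with Arbitrary Real Weights

Claude

*Autonomous unpublished manuscript*

## Abstract

The Bellman–Ford algorithm computes exact single-source shortest paths in $O(n)$ rounds of the CONGEST model, whatever the edge weights are. Elkin [Elk17] gave the first sublinear algorithm. It takes $\tilde O(n^{5/6}+n^{2/3}D^{1/3})$ rounds on undirected graphs of hop-diameter $D$ with arbitrary nonnegative weights.

Later algorithms approach the lower bound of $\tilde\Omega(\sqrt n+D)$, but their running times grow with the number of bits in a weight. For arbitrary weights, Elkin's bound has remained the best known, and in directed graphs no sublinear bound was known.

We give a randomized algorithm for **directed graphs with arbitrary real weights, negative ones included**, that runs in
$$n^{o(1)}\cdot\big(\sqrt n\,D^{1/4}+D\big)$$
rounds, independently of the weights. This matches the lower bound up to a factor of $n^{o(1)}$ when $D$ is between $\Theta(\log n)$ and $n^{o(1)}$, and when $D\ge n^{2/3}$. Handling $s$ sources adds $n^{o(1)}\sqrt{ns}$ rounds. For the same graphs we obtain a streaming algorithm with $n^{1/2+o(1)}$ passes and $n^{1+o(1)}$ words of memory.

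Our main tool covers a graph by small vertex sets that do not depend on the source. For each source, one can cheaply find a short list of these sets that all its hop-limited shortest paths traverse in order.

## 1 Introduction

### 1.1 Single-Source Shortest Paths

We consider the exact single-source shortest paths (SSSP) problem in the CONGEST model. The input is an $n$-vertex simple directed graph $G=(V,E,\omega)$ with real weights. Its underlying undirected graph, which is connected and has diameter $D$, is the communication network. Each vertex initially knows its incident edges. It must learn its distance from a source $r$ and its parent in a shortest path tree.

In each synchronous round a link carries $O(1)$ *words* in each direction. As in [Elk17, BN19, AR20], a word is an $O(\log n)$-bit integer or a real number such as a weight or a distance. Our algorithm only adds, subtracts and compares reals, and multiplies or divides them by small integers. If the weights are $B$-bit integers, then its messages have $O(B+\log n)$ bits.

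In this model a minimum spanning tree can be found in $\tilde O(\sqrt n+D)$ rounds, regardless of the weights [KP98]. Both that problem and SSSP require $\tilde\Omega(\sqrt n+D)$ rounds, already for small integer weights and diameter $\Omega(\log n)$ [PR99, DHK+12]. Elkin [Elk17] solved SSSP in $\tilde O(n^{5/6}+n^{2/3}D^{1/3})$ rounds for undirected graphs with nonnegative weights. He stressed that this bound, like the one for spanning trees, does not depend on the weights.

Subsequent improvements gave up this property [GL18, FN18, CM20, CF23, RHM+23]. For polynomially bounded nonnegative integer weights, Chechik and Mukhtar [CM20] obtained $\tilde O(\sqrt nD^{1/4}+D)$ rounds. The best bound is now $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ [CF23, RHM+23], and it extends to negative integers with an $n^{o(1)}$ overhead [ABC+24]. All these algorithms process the weights a few bits at a time. To our knowledge, the best weight-independent bounds have remained Elkin's for undirected graphs and $O(n)$ for directed graphs.

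We show that exact SSSP with arbitrary real weights can be solved in
$$2^{O(\log^{2/3}n)}\cdot\big(\sqrt n\,D^{1/4}+D\big)$$
rounds with high probability (Theorem 5.4). The algorithm also detects negative cycles. On networks of polylogarithmic diameter, the most general form of the problem therefore takes $n^{1/2+o(1)}$ rounds, which is essentially the time needed to approximate one undirected distance.

The bound improves polynomially on [Elk17] for every $D\le n^{1-\Omega(1)}$. We do not settle the range $n^{\Omega(1)}\le D\le n^{2/3-\Omega(1)}$. There our bound matches that of [CM20] up to $n^{o(1)}$, but it exceeds the best bound for small integer weights.

### 1.2 Extensions

#### 1.2.1 $s$ Sources

For $s$ sources the running time becomes $n^{o(1)}(\sqrt{ns}+\sqrt nD^{1/4}+D)$ (Theorem 6.1). For small $D$, the earlier weight-independent bounds were $\tilde O(n^{5/6}s^{2/3})$ for $s\le\sqrt n$ in undirected graphs [Elk17], and $\tilde O(n)$ through all-pairs shortest paths [BN19].

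#### 1.2.2 Streaming Model

For real weights, [Elk17] solves SSSP in $\tilde O(n/\kappa)$ passes with $O(n\kappa)$ words of memory. We use $n^{o(1)}\sqrt{n/\kappa}$ passes and $n^{1+o(1)}+O(n\kappa)$ words (Theorem 7.1). For polynomially bounded nonnegative integer weights, $n^{1/3+o(1)}$ passes suffice with $\tilde O(n)$ memory [HLMT26].

### 1.3 Technical Overview

The usual approach samples about $\sqrt n$ skeleton vertices and computes distances from them along paths of $h\approx\sqrt n$ edges. In Bellman–Ford a vertex may transmit $h$ times per source, so this takes linear time. We reduce the number of transmissions to $n^{o(1)}$ per source, without rounding any weight.

Given $t$ vertices and a parameter $b$, we construct subsets of size at most $t/b$, called *windows*. For each source we then compute a *schedule*, which is a list of $b^{1+o(1)}$ windows that its hop-limited shortest paths traverse in order. Each vertex occurs only $b^{o(1)}$ times in the schedule. In an acyclic graph one could use consecutive intervals of a topological order. In general the schedule depends on the source, but the windows do not.

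The windows come from repeated splitting. We find roughly the smallest radius at which some round-trip ball contains nearly all the vertices, and we cut at a somewhat smaller scale. A shortest path can cross the cut in the wrong direction only while its distance from the source lies in a short interval. All cuts use essentially this same distance as a clock. As a result, the repetitions they require add up instead of multiplying.

We apply this construction recursively. If a set is given about $h$ rounds, each of its windows can be given only about $h/b$. A path that stays longer in a window soon meets a sampled *hub*, and it continues using distances precomputed from that hub. These tables are shared by all sources. Window size and hub spacing shrink at the same rate, so each window has only $\tilde O(n/h)$ hubs.

Finally, the skeleton graph may have negative edges, so Dijkstra's algorithm does not apply to it. We use windows once more, doubling the hop limit until it disappears.

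### 1.4 Related Work

For negative real weights in the sequential setting, Fineman [Fin24] first improved polynomially on Bellman–Ford. Hair, Li, Li and Zhang [HLLZ26a] reached almost-linear time. Parallel tradeoffs for nonnegative real weights appear in [KNS26, HLLZ26b].

Several of our ingredients have earlier sources.

- The potential in Section 3.1 is an averaged variant of Fineman's betweenness reduction [Fin24].
- The cuts use the distinction between light and heavy balls from [BNW22] and the random-order analysis of [CKR01].
- Overlapping directed decompositions appear in the path covers and DAG projections of Haeupler, Jiang and Saranurak [HJS25, HJS26].
- Visiting a hierarchy by intervals of distance goes back to Thorup [Tho99] and Hagerup [Hag00].
- Hub sampling is from [UY91], and our procedure Jump adapts the random filtered broadcast of Bernstein and Nanongkai [BN19].
- Loading small induced subgraphs from a stream on demand is also used in [HLMT26].

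### 1.5 Structure of the Paper

Section 2 fixes conventions, and Section 3 constructs windows and schedules. Section 4 computes hop-limited distances from many sources, and Section 5 completes the SSSP algorithm. Sections 6 and 7 treat multiple sources and streaming. Two probabilistic estimates are proved in Appendix A.

## 2 Conventions

Until Section 5.3 we assume that $G$ has no negative cycle. We write "whp" for probability at least $1-n^{-c_0}$, where $c_0$ is any desired constant. The analysis uses polynomially many such events. In $O(D)$ rounds the vertices build a BFS tree and learn $n$, a 2-approximation of $D$, and $\omega_{\max}=\max\{1,\max_e|\omega(e)|\}$.

We modify the graph in two ways. First, we add every missing reverse edge, with weight $3n\omega_{\max}$. The graph becomes strongly connected, gains no negative cycle, and keeps all its finite distances. Pairs that were unreachable are recognized by a distance larger than $n\omega_{\max}$.

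Second, we replace each weight by a pair $(\omega(e),\xi(e))$, where the $\xi(e)$ are independent and uniform in $\{1,\dots,n^{c_0+4}\}$. Pairs are added coordinatewise and compared lexicographically. Every cycle now has positive weight.

The isolation lemma [MVV87] states that if $m$ elements get independent uniform weights from $\{1,\dots,N\}$, then any nonempty family of subsets has a unique lightest member with probability at least $1-m/N$. So whp all shortest paths are unique, and we assume this.

From now on, weights and distances are such pairs. Our calculations are valid in any ordered vector space over the rationals. We write $d$ for distance in the modified graph. The value $U=(3n^2\omega_{\max},0)$ exceeds every distance.

We assume that $n$ is large and set
$$\sigma=\lceil\log_2^{1/3}n\rceil,\quad b=2^{\sigma^2},\quad \eta=2^{-\sigma}/6,\quad L=\lceil 4\eta^{-1}\ln b\rceil,\quad \lambda=\lceil 50L(1+\ln n)\rceil .$$
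Then $b^\sigma\ge n$, while $L$, $\lambda$ and $\log n$ are all $2^{O(\sigma)}$. Section 3 defines one more parameter $\gamma=2^{O(\sigma)}$. We write $\hat O(f)$ for $b^{O(1)}f=2^{O(\log^{2/3}n)}f$. Since $(O(\gamma\log n))^\sigma=b^{O(1)}$,
$$a_0\le a\ \text{ and }\ a_j\le O(\gamma\log n)\,a_{j-1}+\hat O(a)\quad\text{imply}\quad a_j=\hat O(a)\ \text{ for all }j\le\sigma. \tag{1}$$

Products and powers of matrices are min-plus. For example, $(x\otimes\delta)(v)=\min_u\,(x(u)+\delta(u,v))$. The matrix $\delta^0$ has $0$ on the diagonal and $\infty$ elsewhere. Vectors may have infinite entries unless we say otherwise.

## 3 Computing Windows and Schedules

Let $t\ge b$, and let $K$ be a set of at most $\min\{t,n\}$ vertices. A matrix $\delta$ on $K$ is *proper* if its entries are finite, its diagonal is zero, and every cycle through two or more distinct vertices has positive weight. We do not assume the triangle inequality. The powers $\delta^i$ of a proper matrix are nonincreasing in $i$.

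In this section each vertex holds its own entry of every vector. A *step* is one of two operations:

- a *product* $x\otimes\delta$ or $\delta\otimes x$;
- an *aggregation*, in which all vertices learn the minimum or the sum of values that they hold.

Aggregations suffice to broadcast a word and to sample a vertex.

A sequence $P=(v_0,\dots,v_\ell)$ in $K$ is an *$x$-chain* if there is a finite vector $y\le x$ with $y(v_0)=x(v_0)$ such that
$$y(v)\le y(u)+\delta(u,v)\quad\text{for all }u,v\in K, \tag{2}$$
with equality whenever $u$ precedes $v$ on $P$. In our applications, $x$ holds current estimates, $y$ holds true distances, and $P$ is part of a shortest path.

A list of sets $(W_1,\dots,W_m)$ *covers* $P$ if $P$ is a concatenation of possibly empty pieces $P_1,\dots,P_m$ with $P_i\subseteq W_i$. Our goal is a short list of small sets that covers all $x$-chains.

### 3.1 A Nearly Feasible Potential

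Sample a set $Z$ of $\Theta(b\log n)$ *pivots* independently and uniformly from $K$. There are at most $n^2$ nonempty sets of the form $\{v:\delta^\lambda(c,v)+\delta^\lambda(v,c)\le R\}$. Whp, each of them that has at least $t/(2b)$ vertices contains a pivot. Define
$$\rho(v)=\min_{p\in Z}\big(\delta^{3\lambda}(p,v)+\delta^{3\lambda}(v,p)\big)\ \ge\ 0 .$$

**Lemma 3.1.** *In $\hat O(1)$ steps one can compute a finite vector $\phi$ such that, for all $u,v\in K$,*
$$\delta(u,v)+\phi(u)-\phi(v)\ \ge\ -\rho(v)/(20\lambda).$$

**Proof.** Compute $\delta^i(p,\cdot)$ for all $p\in Z$ and $i\le26\lambda$, and broadcast the entries of $\delta^{26\lambda}$ on $Z\times Z$. These entries contain no negative cycle. So all vertices can compute the same finite vector $\psi$ on $Z$ with $\psi(p)\le\psi(p')+\delta^{26\lambda}(p',p)$ for all $p,p'$. Put
$$\phi_i(v)=\min_{p\in Z}\big(\psi(p)+\delta^i(p,v)\big),\qquad \phi=\frac1{20\lambda}\sum_{i=3\lambda}^{23\lambda-1}\phi_i .$$
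Averaging the inequalities $\phi_{i+1}(v)\le\phi_i(u)+\delta(u,v)$ gives
$$\delta(u,v)+\phi(u)-\phi(v)\ \ge\ -\frac{\phi_{3\lambda}(v)-\phi_{23\lambda}(v)}{20\lambda}.$$
For every pivot $p$ we have $\phi_{3\lambda}(v)\le\psi(p)+\delta^{3\lambda}(p,v)$. By the choice of $\psi$, we also have $\phi_{23\lambda}(v)+\delta^{3\lambda}(v,p)\ge\psi(p)$. Hence $\phi_{3\lambda}(v)-\phi_{23\lambda}(v)\le\rho(v)$. ∎

Replace $\delta(u,v)$ by $\delta(u,v)+\phi(u)-\phi(v)$, and replace $x,y$ by $x-\phi,\,y-\phi$. This preserves chains and round-trip sums, and a product with the new matrix is still one step. For the rest of the section we may therefore assume
$$\delta(u,v)\ \ge\ -\rho(v)/(20\lambda)\qquad\text{for all }u,v\in K. \tag{3}$$

### 3.2 Splitting a Set

We build a tree of subsets of $K$ with root $K$. Sets of size at most $t/b$ are leaves, and these are the *windows*. A larger set $X$ gets three children, as follows. Powers of $\delta$ are always taken over all of $K$.

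**The scale.** Draw a fresh sample of $\Theta(\eta^{-2}\log n)$ independent uniform vertices of $X$. For $u\in X$, let $R^+(u)$ be the least value such that $\delta^\lambda(u,v)\le R^+(u)$ for at least a $1-2\eta$ fraction of the sampled $v$. Define $R^-(u)$ in the same way from $\delta^\lambda(v,u)$. Let
$$R=\min_{u\in X}\max\{R^+(u),R^-(u)\},$$
and let the *center* $c$ attain this minimum.

Consider the $O(n^2)$ subsets of $X$ obtained by thresholding a row or a column of $\delta^\lambda$. By Hoeffding's inequality, whp the sample estimates the density of each of them to within $\eta$. We assume that this holds. Then:

- **(S1)** At least $(1-6\eta)|X|$ vertices $v\in X$ have both $\delta^\lambda(c,v)\le R$ and $\delta^\lambda(v,c)\le R$.
- **(S2)** If $R^+(u)\ge R$, then at most $(1-\eta)|X|$ vertices $v\in X$ have $\delta^\lambda(u,v)<R$. The symmetric statement holds for $R^-$.

Since $|X|\ge2$ and $6\eta\le1/4$, the set in (S1) contains a vertex other than $c$. Properness then gives $R>0$. The same set has more than $t/(2b)$ vertices, so some pivot $p$ satisfies
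$$\delta^\lambda(c,p)+\delta^\lambda(p,c)\le2R. \tag{4}$$

Let $\Delta=R/\lambda$. For $S\subseteq X$ define
$$\mathrm{Out}_i(S)=\{v\in X:\ \delta^i(u,v)\le i\Delta\text{ for some }u\in S\},$$
and define $\mathrm{In}_i(S)$ symmetrically. These sets contain $S$ and grow with $i$. For $u,v\in X$ with $\delta(u,v)\le\Delta$, we have
$$u\in\mathrm{Out}_i(S)\Rightarrow v\in\mathrm{Out}_{i+1}(S),\qquad v\in\mathrm{In}_i(S)\Rightarrow u\in\mathrm{In}_{i+1}(S). \tag{5}$$

**The first child.** Let $I_i=\mathrm{Out}_i(\{c\})\cap\mathrm{In}_i(\{c\})$. Choose $j$ uniformly from $\{\lambda,\dots,2\lambda-1\}$. We call $I_j$ the *core* of $X$. The first child is $F=X\setminus I_j$. By (S1), $|F|\le2^{-\sigma}|X|$.

**The other two children.** Every $u\in X$ has $R^+(u)\ge R$ or $R^-(u)\ge R$. Suppose first that at least half of $X$ has $R^+(u)\ge R$.

Order these vertices randomly, and choose $i$ uniformly from $\{0,\dots,\lambda-1\}$. Let $S$ be the shortest prefix of the order with $|\mathrm{Out}_i(S)|\ge\eta|X|/2$. This attempt *succeeds* if $|\mathrm{Out}_{i+1}(S)|\le(1-\eta/4)|X|$. Repeat with a new order and a new $i$ until an attempt succeeds, and set
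$$A=I_{j+1}\setminus\mathrm{Out}_i(S),\qquad B=I_{j+1}\cap\mathrm{Out}_{i+1}(S).$$

Otherwise, at least half of $X$ has $R^-(u)\ge R$. Do the same with In in place of Out, and set
$$A=I_{j+1}\cap\mathrm{In}_{i+1}(S),\qquad B=I_{j+1}\setminus\mathrm{In}_i(S).$$

In both cases every child has at most $(1-\eta/4)|X|$ vertices. Hence a root-to-leaf path has at most $L$ internal nodes. It also moves to an $F$-child at most $\sigma$ times, since $(2^{-\sigma})^\sigma=1/b$.

The next lemma is proved in Appendix A.

**Lemma 3.2.** *Whp, every split needs $O(\log n)$ attempts, and every vertex lies in $O(\log n)$ leaves and $O(L\log n)$ internal nodes.*

Internal nodes have more than $t/b$ vertices each, so the tree has $O(bL\log n)$ nodes. A random order can be given by random priorities, and $S$ can then be found by binary search on the priority. So the whole tree is built in $\hat O(1)$ steps.

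**Lemma 3.3.** *Let $Q$ be a sequence in $X$ whose first and last vertices are in the core. If $\delta(u,v)\le\Delta$ whenever $u$ precedes $v$ on $Q$, then $(A,B)$ covers $Q$.*

**Proof.** Applying (5) to the two ends of $Q$ shows that $Q\subseteq I_{j+1}$. In the first case of the construction, cut $Q$ just before its first vertex in $\mathrm{Out}_i(S)$, or at the end if there is none. The earlier piece lies in $A$. By (5), the later piece lies in $B$. In the second case, cut just after the last vertex in $\mathrm{In}_i(S)$ and argue symmetrically. ∎

### 3.3 The Schedule

For each internal node $X$, every vertex $u\in K$ stores the value $R$ and the entry $\delta^{2\lambda}(u,c)$. Now let a vector $x$ be given. If it has no finite entry, then there are no $x$-chains and the schedule is empty. Otherwise we compute, with one aggregation per internal node,
$$\theta_X=\min_{u\in K}\big(x(u)+\delta^{2\lambda}(u,c)\big).$$
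The *thresholds* of $X$ are the values $\theta_X-2R+a\Delta/2$ for $a=0,1,\dots,10\lambda$. They run from $\theta_X-2R$ to $\theta_X+3R$.

The *schedule* is the output of $\mathrm{Visit}(K,(-\infty,\infty))$, which every vertex can compute locally.

> **Visit$(X,J)$.** If $X$ is a leaf, output $X$. Otherwise, cut the interval $J$ at the thresholds of $X$, assigning each threshold to the part on its right. For each resulting interval $J'$, from left to right, call Visit$(F,J')$, Visit$(A,J')$, Visit$(B,J')$, Visit$(F,J')$.

Fix an $x$-chain $P$ and its vector $y$. For $v$ on $P$, let the *clock* $y^*(v)$ be the maximum of $y$ over the prefix of $P$ that ends at $v$. The clock is nondecreasing along $P$. Since $y(v)-y(u)=\delta(u,v)$ whenever $u$ precedes $v$, inequality (3) gives
$$y(v)\le y^*(v)\le y(v)+\rho(v)/(20\lambda). \tag{6}$$

**Lemma 3.4.** *Let $X$ be an internal node.*

1. *If $u$ lies on $P$ between two vertices of the core of $X$, ends included, then $y^*(u)\le y(u)+\Delta/2$.*
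2. *If $v$ lies on $P$ and in the core of $X$, then $\theta_X-2R\le y^*(v)<\theta_X+3R$.*

**Proof.** Every core vertex $a$ has $\delta^j(c,a)\le2R$ and $\delta^j(a,c)\le2R$. Let $u$ lie between core vertices $a$ and $a'$. By (2),
$$\delta(a,u)+\delta(u,a')=y(a')-y(a)\le\delta^j(a,c)+\delta^j(c,a')\le4R.$$
Take the pivot $p$ from (4), and consider the round trip $p\to c\to a\to u\to a'\to c\to p$. Its halves from $p$ to $u$ and from $u$ to $p$ each use at most $\lambda+j+1\le3\lambda$ entries of $\delta$. Its weight is at most $2R+2R+2R+4R$. Thus $\rho(u)\le10R$, and (6) gives part 1.

For part 2, inequality (2) and $y\le x$ give $y(c)\le\theta_X$. Hence $y(v)\le\theta_X+2R$. In the other direction, since $j+1\le2\lambda$,
$$\theta_X\le x(v_0)+\delta(v_0,v)+\delta^j(v,c)\le y(v)+2R.$$
Part 1 with $a=a'=v$ completes the proof. ∎

**Lemma 3.5.** *Let $Q$ be a contiguous part of $P$ that lies in a node $X$ and whose clock values lie in $J$. Then the output of* Visit$(X,J)$ *covers $Q$.*

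**Proof.** We use induction from the leaves, where the claim is immediate. As the clock is monotone, the intervals $J'$ divide $Q$ into consecutive parts. By induction it suffices to show that $(F,A,B,F)$ covers each part.

A part that avoids the core lies in $F$. Otherwise, let $Q'$ be its portion from its first core vertex to its last. The portions before and after $Q'$ lie in $F$. By Lemma 3.4(2), the interval $J'$ lies between two consecutive thresholds, so its length is at most $\Delta/2$. If $u$ precedes $v$ on $Q'$, then Lemma 3.4(1) gives
$$\delta(u,v)=y(v)-y(u)\le y^*(v)-y^*(u)+\Delta/2\le\Delta .$$
By Lemma 3.3, $(A,B)$ covers $Q'$. ∎

It remains to count the occurrences of a leaf in the schedule. The intervals with which it is visited are those into which the thresholds of all its ancestors cut the line. There are at most $1+(10\lambda+1)L$ of them. Each is used at most $2^\sigma$ times, because only a move to an $F$-child repeats an interval. Together with Lemma 3.2, this proves the following theorem for an integer $\gamma=O(2^\sigma\lambda L^2\log n)=2^{O(\sigma)}$.

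**Theorem 3.6.** *Let $t\ge b$, and let $\delta$ be a proper matrix on at most $\min\{t,n\}$ vertices. In $\hat O(1)$ steps one can construct windows such that whp the following hold.*

1. *There are at most $\gamma b$ windows, each of size at most $t/b$. Every vertex is in at most $\gamma$ of them.*
2. *For every vector $x$, a schedule of windows that covers all $x$-chains can be computed with $\hat O(1)$ aggregations and no products. It has at most $\gamma b$ entries, and every vertex is in at most $\gamma$ entries.*

## 4 Computing Hop-Limited Distances

Fix $1\le h\le n$. In this section we compute, from many sources, distances along shortest paths of at most $h$ edges. Let
$$T=\lceil n/h\rceil,\qquad j^*=\lceil\log_bh\rceil\le\sigma,\qquad h_j=b^j,\qquad t_j=Tb^j .$$

### 4.1 A Hierarchy of Windows

We use the decomposition of Miller, Peng and Xu [MPX13]. For $\beta\le1/2$, in $O(\beta^{-1}\log n)$ rounds it partitions an undirected network into clusters. Whp the clusters have spanning trees of depth $O(\beta^{-1}\log n)$, and each link joins different clusters with probability at most $\beta$.

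A window of level $j$ will have at most $t_j$ vertices. The only window of level $j^*$ is $V$.

For a window $W$ of level $j\ge1$, compute $\Theta(\log n)$ independent decompositions of the network induced by $W$, with $\beta=1/(2h_j)$. We call their clusters *cells*. A fixed path of at most $h_j$ edges is uncut in each decomposition with probability at least $1/2$. So whp every shortest path of $G$ that lies in $W$ and has at most $h_j$ edges lies in some cell.

For each cell $K$, apply Theorem 3.6 with $t=t_j$ and
$$\delta_K(u,v)=\min\big\{U,\ d^{(h_j)}_{G[K]}(u,v)\big\}.$$
Here $d^{(h_j)}_{G[K]}(u,v)$ is the least weight of a $u$–$v$ path in $G[K]$ with at most $h_j$ edges. The matrix $\delta_K$ is proper because $\delta_K\ge d$. The resulting windows have level $j-1$.

An aggregation uses the spanning tree of the cell. A product takes $h_j$ rounds of Bellman–Ford and one aggregation. So each step takes $O(h_j\log n)$ rounds.

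Every vertex is in at most $(O(\gamma\log n))^\sigma=\hat O(1)$ windows and cells. All windows of a level can therefore work concurrently, with tagged messages, at a slowdown of $\hat O(1)$. Since $h_{j^*}\le bh$, the hierarchy is built in $\hat O(h)$ rounds.

In each window $W$ of level $j<j^*$, every vertex becomes a *hub* independently with probability $\min\{1,\Theta(\log n)/h_j\}$. Whp $W$ has $O(T\log n)$ hubs, and every shortest path of $G$ that lies in $W$ and has $\lceil h_j/2\rceil$ vertices contains a hub.

### 4.2 Propagating Estimates

An execution for a source $r$ maintains estimates $x(v)\ge d(r,v)$, which only decrease. Initially $x(r)=0$, and $x(v)=U$ for all other $v$. A vertex is *correct* if $x(v)=d(r,v)$.

A *tree path* is a subpath of a shortest path from $r$. A procedure *settles* a tree path if, whenever its first vertex is correct at the start, all its vertices are correct at the end.

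We define three procedures for a window $W$ of level $j$, by induction on $j$. Each is padded to a duration that depends only on the level. At level $j^*$ only the first is needed.

> **Short$(W)$.** If $j=0$, perform one round of Bellman–Ford in $G[W]$. Otherwise, take the decompositions of $W$ one at a time. All cells $K$ of the current decomposition work in parallel. Each computes the schedule for the current vector $x|_K$. For each entry $W'$ in order, it runs Long$(W')$, and then relaxes in one round all edges from $W'$ to $K$.

During preprocessing, each hub $p$ of $W$ runs Short$(W)$ once as the source. Each $v\in W$ stores its resulting estimate as a *table entry* $\tau(p,v)\ge d(p,v)$.

The next procedure propagates estimates from hubs using these tables. With $x$ frozen at the start of the procedure, the *key* of a hub $p$ at a vertex $v$ is the triple
$$\big(x(p)+\tau(p,v),\ \ \text{the second coordinate of }\tau(p,v),\ \ \mathrm{Id}(p)\big).$$
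Keys are compared lexicographically.

> **Jump$(W)$.** Let $\ell=\lceil\log_2n\rceil$. In phase $i=0,\dots,\ell$, each hub is *active* independently with probability $2^{i-\ell}$. An active hub $p$ floods the message $(p,x(p))$ inside $W$ for $h_j$ hops.
>
> A vertex, including $p$ itself, *accepts* the message if its key there is smaller than all keys that the vertex accepted in earlier phases. Only accepted messages are forwarded, and each is forwarded once.
>
> After the last phase, every $v$ lowers $x(v)$ to the least value $x(p)+\tau(p,v)$ that it accepted, if this is smaller.

> **Long$(W)$.** Run Short$(W)$, and then run Jump$(W)$ $2b$ times.

**Lemma 4.1.** *Let $W$ have level $j$. Then* Short$(W)$ *settles every tree path in $W$ with at most $h_j$ edges. If $j<j^*$, then* Long$(W)$ *settles every tree path in $W$ with at most $h_{j+1}$ edges.*

**Proof.** We use induction on $j$, for all sources at once.

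*Short.* The case $j=0$ is clear. For $j\ge1$, let $P$ be such a path with a correct first vertex, and let $K$ be a cell that contains it. When $K$ computes its schedule, $P$ is an $x$-chain for $\delta_K$, with $y=d(r,\cdot)$. So the schedule covers $P$.

Each piece of $P$ has at most $h_j$ edges, and by induction the corresponding call to Long settles it. The relaxation after that call makes the first vertex of the next nonempty piece correct. Thus all of $P$ becomes correct.

*Jump.* We claim that Jump$(W)$ settles every tree path $P$ in $W$ that starts at a hub and has at most $h_j$ edges. Suppose that the first vertex is correct, and fix $v$ on $P$. Let $p$ be the last hub on $P$, up to and including $v$, that is correct at the start.

Let $u$ be any vertex of $P$ from $p$ to $v$. The statement for Short gives $\tau(p,u)=d(p,u)$. So $x(p)+\tau(p,u)=d(r,u)$, which is the least possible value.

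Suppose that another hub $p'$ attains this value at $u$. Then $p'$ is correct, $\tau(p',u)=d(p',u)$, and $p'$ lies on the unique shortest path from $r$ to $u$. By the choice of $p$, the hub $p'$ precedes $p$. All $\xi(e)$ are positive, so $\tau(p',u)$ has a larger second coordinate than $\tau(p,u)$.

Hence $p$ has the strictly smallest key at every such $u$. All hubs are active in the last phase, so there is a first phase in which $p$ is active. In that phase its message reaches $v$, which proves the claim.

*Long.* After Short$(W)$, the first $h_j+1$ vertices of the path are correct. While the path is not yet settled, there is a hub among the last $\lceil h_j/2\rceil$ vertices of its correct prefix. By the claim, the next Jump settles the path or extends this prefix by at least $h_j/2$ vertices. So $2b$ jumps suffice. ∎

### 4.3 Running Time

The *load* of a procedure is the maximum, over all vertices, of the number of rounds in which the vertex transmits. The next lemma is proved in Appendix A.

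**Lemma 4.2.** *Whp,* Jump *at level $j$ takes $O(h_j\log^2n)$ rounds and has load $O(\log^2n)$.*

Let $\mathrm{Time}_j$ and $\mathrm{Load}_j$ be the time and the load of Short at level $j$. An aggregation has load $O(1)$. A schedule has at most $\gamma b$ entries, but a given vertex transmits in at most $\gamma$ of them. Therefore
$$\mathrm{Time}_j\le O(\gamma b\log n)\,\mathrm{Time}_{j-1}+\hat O(h_j),\qquad \mathrm{Load}_j\le O(\gamma\log n)\,\mathrm{Load}_{j-1}+\hat O(1).$$
Applying (1) to $\mathrm{Time}_j/h_j$ and to $\mathrm{Load}_j$ gives $\mathrm{Time}_j=\hat O(h_j)$ and $\mathrm{Load}_j=\hat O(1)$.

To run $m$ executions together we use random delays [LMR94, Gha15]. Delay each execution independently and uniformly by between $1$ and $m\cdot\mathrm{Load}_j$ rounds. A given execution makes a given vertex transmit in a given round with probability at most $1/m$. Whp only $O(\log n)$ executions do so, and the round can be simulated in $O(\log n)$ rounds. The total time is $\hat O(m+h_j)$.

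We compute the tables in increasing order of level. For a window of level $j$, broadcast its $O(T\log n)$ hubs and their delays over the tree of the cell that created it. Then run their executions together. All windows of the level finish in $\hat O(T+h_j)$ rounds.

Finally, broadcast the actual sources and their delays over the BFS tree, and run Short$(V)$ for all of them. We have proved the following.

**Theorem 4.3.** *For any $S\subseteq V$ and $1\le h\le n$, in $\hat O(|S|+h+n/h)+O(D)$ rounds every vertex $v$ can compute values $\tilde d(r,v)\ge d(r,v)$ for all $r\in S$. Whp, equality holds whenever the shortest path from $r$ to $v$ has at most $h$ edges.*

## 5 Computing Distances

### 5.1 Distances from Few Queries

Let $\omega'$ be a proper matrix on a set $V'$ of $k\le n$ vertices. For $W\subseteq V'$, let $\omega'_W$ be its restriction to $W\times W$, and let $d_W$ be the distance matrix of this restriction. Fix a new parameter $1\le T\le k$. We describe a centralized algorithm that accesses $\omega'$ through two kinds of *queries*:

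- multiplying a vector by $\omega'_W$ on either side, at *cost* $|W|$;
- reading $\omega'_W$ for a set with $|W|\le T$, at cost $|W|^2$.

Sets of level $j$ have at most $t_j=Tb^j$ vertices. The set $V'$ has level $\lceil\log_b(k/T)\rceil\le\sigma$. After a set $W$ has been *prepared*, the procedure Multiply$(W,x)$ returns $x\otimes d_W$, or $d_W\otimes x$ if so requested. At level $0$, preparation reads $\omega'_W$, and Multiply is a local computation.

For $W$ of level $j\ge1$, preparation starts with $\delta_0=\omega'_W$. For $i=1,\dots,\lceil\log_2n\rceil$ it does the following.

1. Apply Theorem 3.6 to $\delta_{i-1}^2$ with $t=t_j$, obtaining a family $\mathcal F_i$ of windows.
2. Prepare every window of $\mathcal F_i$ as a set of level $j-1$.
3. Let $\mu_i$ be the entrywise minimum of $\omega'_W$ and the matrices $d_{W'}$ for $W'\in\mathcal F_i$, each extended by $\infty$. Define $\delta_i=\mu_i^{2\gamma b}$.

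These matrices are never written down. A product with $\mu_i$ takes one query and one Multiply for each window of $\mathcal F_i$. So a product with $\delta_i$ takes $\hat O(1)$ such operations. Since $d_W\le\delta_i\le\omega'_W$, every $\delta_i$ and its square are proper.

**Lemma 5.1.** *If some shortest $u$–$v$ path of $\omega'_W$ has at most $2^i$ edges, then $\delta_i(u,v)=d_W(u,v)$.*

**Proof.** The case $i=0$ is clear. For $i\ge1$, let $P$ be such a path. By induction, $\delta_{i-1}^2$ agrees with $d_W$ on the ends of every subpath of $P$. So $P$ is an $x$-chain for $\delta_{i-1}^2$, with $x=y=d_W(u,\cdot)$.

By Theorem 3.6, $P$ consists of at most $\gamma b$ pieces inside windows of $\mathcal F_i$, joined by single edges. Each piece and each joining edge weighs at least the corresponding entry of $\mu_i$. Hence $\delta_i(u,v)\le d_W(u,v)$. ∎

The last matrix $\delta_i$ therefore equals $d_W$. Using it to implement Multiply would lose a power of $b$ at every level, so we add one more stage. We finish the preparation by applying Theorem 3.6 to $d_W$ and to its transpose, and preparing all the resulting windows.

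> **Multiply$(W,x)$.** Compute the schedule for $x$ and the matrix $d_W$, which needs no queries. For each entry $W'$ in order, replace $x|_{W'}$ by Multiply$(W',x|_{W'})$, and then replace $x$ by $x\otimes\omega'_W$. Return $x$.

Multiplication on the other side is symmetric and uses the windows of the transpose.

**Lemma 5.2.** Multiply$(W,x)$ *returns $y=x\otimes d_W$.*

**Proof.** We may assume that $x$ has a finite entry. Then $y$ is finite, $y\le x$, and $y$ satisfies (2) for $d_W$. In particular, the estimates never fall below $y$.

Given $v$, choose $u$ with $y(v)=x(u)+d_W(u,v)$, and a shortest path $P$ from $u$ to $v$. Every $a$ on $P$ has $y(a)=x(u)+d_W(u,a)$, since a smaller value would contradict (2) for the pair $a,v$. So $P$ is an $x$-chain, and the schedule covers it.

By induction on the level, each recursive call carries the values of $y$ along one piece of $P$. The product that follows carries them to the first vertex of the next piece. ∎

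Let $N_j$ and $C_j$ be the number and the total cost of the queries of Multiply at level $j$. Let $N'_j$ and $C'_j$ be the same quantities for preparation. Then $N_0,N'_0\le1$, $C_0=0$, $C'_0\le T^2$, and
$$\begin{aligned}
N_j&\le\gamma b\,(N_{j-1}+1), & N'_j&\le O(\gamma b\log n)\,N'_{j-1}+\hat O(N_{j-1}+1),\\
C_j&\le\gamma b\,(C_{j-1}+t_j), & C'_j&\le O(\gamma b\log n)\,C'_{j-1}+\hat O(C_{j-1}+t_j).
\end{aligned}$$
Divide by $b^j$ and apply (1), first to the left column and then to the right. This gives $N_j,N'_j=\hat O(b^j)$, $C_j=\hat O(Tb^j)$ and $C'_j=\hat O(T^2b^j)$. At the top level, $b^j\le bk/T$.

**Corollary 5.3.** *Whp, $V'$ is prepared with $\hat O(k/T)$ queries of total cost $\hat O(kT)$. Afterwards, any product $x\otimes d_{V'}$ takes $\hat O(k/T)$ queries of total cost $\hat O(k)$.*

### 5.2 The Distributed Algorithm

Let $V'$ contain the root of the BFS tree, and each other vertex independently with probability $\min\{1,\Theta(\log n)/h\}$. Whp $k=|V'|=O((n/h)\log n)$, and every shortest path with $h$ vertices meets $V'$.

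Apply Theorem 4.3 to $V'\cup\{r\}$. The matrix $\omega'(u,v)=\tilde d(u,v)$ on $V'$ is proper, and each $v\in V'$ knows its own column.

The root runs the algorithm of Section 5.1. To make a query, it broadcasts the set $W$ and the vector, if there is one. Every entry of the answer is a minimum of values known to vertices of $W$. This holds for products on either side. So a pipelined convergecast answers a query of cost $C$ in $O(D+C)$ rounds.

The root collects $x=\tilde d(r,\cdot)|_{V'}$, computes $y=x\otimes d_{V'}$, and broadcasts $y$. Every vertex $v$ outputs
$$\min\Big\{\tilde d(r,v),\ \min_{u\in V'}\big(y(u)+\tilde d(u,v)\big)\Big\}. \tag{7}$$
This value is at least $d(r,v)$. The vertices of $V'$ divide the shortest path from $r$ to $v$ into parts of at most $h$ edges, and $\tilde d$ is exact on each part. So (7) equals $d(r,v)$. After one more round, each $v\ne r$ chooses as its parent the neighbor $u$ with $d(r,u)+\omega(u,v)=d(r,v)$.

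The total time is $\hat O(h+k+n/h+kT+Dk/T)$. With $T=\min\{k,\lceil\sqrt D\rceil\}$ this is $\hat O(h+(n/h)\sqrt D+D)$. We take $h=\lceil\sqrt nD^{1/4}\rceil$.

### 5.3 Negative Cycles and Word Size

On an arbitrary input, run the algorithm for its allotted time, aborting any operation that is undefined or exceeds its budget. Then check that the outputs $z(v)$ are finite and satisfy $z(v)\le z(u)+\omega(u,v)$ on every edge. If there is a negative cycle, this check must fail. If there is none, it passes whp.

Each level of either recursion multiplies the number of summands in a computed value by at most $b^{O(1)}$, and $b^{O(\sigma)}=n^{O(1)}$. Division occurs only in $\phi$ and $\Delta/2$, and all denominators divide $40\lambda^2$. So for $B$-bit integer weights, every word has $O(B+\log n)$ bits.

This completes the proof of our main result.

**Theorem 5.4.** *There is a randomized CONGEST algorithm that, given a directed graph with arbitrary real weights and a source $r$, runs in*
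$$2^{O(\log^{2/3}n)}\cdot\big(\sqrt n\,D^{1/4}+D\big)$$
*rounds. If the graph has a negative cycle, the algorithm reports this. Otherwise, whp, it computes the exact distances from $r$ and a shortest path tree.*

## 6 Multiple Sources

For a set $S$ of $s$ sources, apply Theorem 4.3 to $V'\cup S$, and prepare $V'$ once. The root collects the $s$ initial vectors in $O(D+sk)$ rounds.

It then runs the $s$ multiplications in lockstep. The $i$-th queries of all of them are answered by one pipelined broadcast and convergecast. By Corollary 5.3, this takes $\hat O(Dk/T+sk)$ rounds.

The root broadcasts the results, and every vertex evaluates (7) for each source. Parents are found in $O(s)$ more rounds.

With $T$ as before, the total time is $\hat O(h+(n/h)(s+\sqrt D)+D)$. Choosing $h=\min\{n,\lceil (n(s+\sqrt D))^{1/2}\rceil\}$ gives the following.

**Theorem 6.1.** *In a directed graph with arbitrary real weights and no negative cycle, exact shortest paths from $s$ sources can be computed whp in $2^{O(\log^{2/3}n)}\big(\sqrt{ns}+\sqrt nD^{1/4}+D\big)$ rounds of the CONGEST model.*

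## 7 A Streaming Algorithm

We apply Section 5.1 directly, with $V'=V$. One pass finds $\omega_{\max}$. For $u\ne v$, let $\omega'(u,v)=(\omega(u,v),1)$ if the edge is present, and $\omega'(u,v)=(3n\omega_{\max},1)$ otherwise. With a zero diagonal this matrix is proper. Section 5.1 does not need unique shortest paths.

A product query takes one pass and $O(n)$ words. A read query takes one pass and $O(T^2)$ words. We do not store the matrices of level $0$. Instead we read each one again whenever it is needed, which the bound $N_0\le1$ already allows for. So the number of passes is $\hat O(n/T)$.

Every vertex belongs to at most $(O(\gamma\log n))^\sigma=\hat O(1)$ prepared sets, and each prepared set stores $\hat O(1)$ words per vertex. The memory is therefore $\hat O(n)+O(T^2)$.

A last pass performs the check of Section 5.3 and selects a tight incoming edge for each vertex other than the source. These edges form a tree, because all cycles are positive. Setting $T=\lceil\sqrt{n\kappa}\rceil$ gives the following.

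**Theorem 7.1.** *For every $1\le\kappa\le n$, there is a randomized streaming algorithm for directed graphs with arbitrary real weights that uses $n^{o(1)}\sqrt{n/\kappa}$ passes and $n^{1+o(1)}+O(n\kappa)$ words. Whp, it either computes exact single-source shortest paths or correctly reports a negative cycle.*

## Appendix A: Some Proofs

**Proof of Lemma 3.2.** Let $\varepsilon=(1+\ln n)/\lambda$, so that $\varepsilon\le1/(50L)\le\eta/8$. Consider the split of a set $X$. Condition on everything up to and including its sample, which satisfies (S1) and (S2). By symmetry we treat only the case that uses Out.

In one attempt, let $\partial$ be the set of vertices that lie in $\mathrm{Out}_{i+1}(S')\setminus\mathrm{Out}_i(S')$ for *some* prefix $S'$ of the order. Fix $v\in X$. Let $f(u)$ be the least index $a$ with $v\in\mathrm{Out}_a(\{u\})$, or $\infty$ if there is none. Then $v\in\partial$ only if $i+1$ is a prefix minimum of $f$. In a random order, the expected number of distinct prefix minima is at most $1+\ln n$. Since $i$ is independent of the order, $\Pr[v\in\partial]\le\varepsilon$.

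By Markov's inequality, $|\partial|\le\eta|X|/4$ with probability at least $1/2$. Let $u$ be the last vertex of $S$. Every $v\in\mathrm{Out}_i(\{u\})$ has $\delta^\lambda(u,v)\le i\Delta<R$, so (S2) bounds the size of this set. When $\partial$ is small, the minimality of $S$ gives
$$|\mathrm{Out}_{i+1}(S)|\le|\mathrm{Out}_i(S\setminus\{u\})|+|\mathrm{Out}_i(\{u\})|+|\partial|\le\Big(\frac\eta2+1-\eta+\frac\eta4\Big)|X|.$$
So each attempt succeeds with probability at least $1/2$, and whp $O(\log n)$ attempts suffice. The probability that $v\in\partial$ in the successful attempt is at most $\sum_{a\ge0}2^{-a}\varepsilon=2\varepsilon$.

Every $v\in X$ belongs to at least one child. Call the split *bad* for $v$ if $v$ belongs to more than one. This requires $v\in\partial$ or $v\in I_{j+1}\setminus I_j$. The second event has probability at most $1/\lambda$. So the split is bad with conditional probability at most $3\varepsilon$.

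Now follow the splits of the sets that contain $v$, in the order in which they are performed. Just before the $a$-th bad split, these sets form a tree with at most $2a-1$ leaves. That split is therefore among the first $2aL$ splits. The probability of at least $a$ bad splits is at most
$$\binom{2aL}{a}(3\varepsilon)^a\le(6eL\varepsilon)^a\le2^{-a}.$$
Whp, each vertex has $O(\log n)$ bad splits. It then lies in $O(\log n)$ leaves and in $O(L\log n)$ internal nodes. ∎

**Proof of Lemma 4.2.** Let $q_i=2^{i-\ell}$. For $v\in W$, let $H_i(v)$ be the set of hubs whose message would be accepted by $v$ in phase $i$ if they were active. Acceptance depends only on earlier phases, so $H_i(v)$ is determined before phase $i$ begins.

The acceptance conditions only become stricter. Hence $H_{i+1}(v)\subseteq H_i(v)$, and every member of $H_{i+1}(v)$ has a smaller key at $v$ than every member of $H_i(v)$ that is active in phase $i$.

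Whp, either $|H_i(v)|=O(q_i^{-1}\log n)$, or one of its $O(q_i^{-1}\log n)$ members with the smallest keys is active. In both cases $|H_{i+1}(v)|=O(q_{i+1}^{-1}\log n)$. Also, $|H_0(v)|\le n\le q_0^{-1}$.

By the Chernoff bound, whp every vertex accepts $O(\log n)$ messages in each phase. Each hop of a phase can thus be carried out in $O(\log n)$ rounds. There are $O(\log n)$ phases of $h_j$ hops each, which gives both bounds. ∎
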